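\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\renewcommand{\thesubsection}{\arabic{subsection}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{R\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\DeclareMathOperator{\Res}{Res}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathcal R}
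\newcommand{\D}{\mathbb D}
\newcommand{\h}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\tH}{\widetilde H}
\renewcommand{\O}{\mathcal O}

\title{On the Chow ring of hyper-K\"ahler varieties of $K3^{[n]}$ type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every complex projective hyper-K\"ahler variety $X$ of $K3^{[n]}$ type has a multiplicative Chow--K\"unneth decomposition. This is Beauville's splitting conjecture for such varieties, in the form given by Shen and Vial. In particular, $X$ has a canonical zero-cycle $c_X$: all top degree polynomials in divisors and Chern classes are multiples of $c_X$, and O'Grady's modified diagonal based at $c_X$ vanishes.
\end{abstract}

\subsection{Introduction}

All Chow groups in this paper have rational coefficients. A non-zero holomorphic two-form makes the group of zero-cycles infinite dimensional \cite{Mum}. On a K3 surface the intersection product nevertheless sees only one line in this group.

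\begin{theorem}[\cite{BV}]
A projective K3 surface $X$ has a class $c_X\in\CH_0(X)$ of degree one with the following properties.
\begin{enumerate}
\item The class $c_2(X)$ and all products of two divisors are multiples of $c_X$.
\item The correspondence $(\Delta_X-X\times c_X)^{\otimes 3}$ annihilates the small diagonal of $X^3$.
\end{enumerate}
\end{theorem}

Bazhov \cite{Baz} extended the first statement to general Calabi--Yau hypersurfaces in homogeneous varieties. Behind such results stands Beauville's conjecture \cite{B07} that the Bloch--Beilinson filtration of a hyper-K\"ahler variety splits multiplicatively. Shen and Vial \cite{SV} gave it a form which does not presuppose the filtration. They ask for orthogonal projectors $\pi_i\in\CH^{\dim X}(X\times X)$ with sum $\Delta_X$, lifting the K\"unneth projectors, such that the small diagonal $\delta_X$ satisfies
\[
\pi_k\circ\delta_X\circ(\pi_i\otimes\pi_l)=0\qquad\text{for }k\ne i+l .
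\]
This is a \emph{multiplicative Chow--K\"unneth decomposition}. The groups $\CH^i(X)_{(s)}=\pi_{2i-s}\CH^i(X)$ then form a bigraded ring.

The conjecture is known for Hilbert schemes of K3 surfaces \cite{SV,Vi}, generalized Kummer varieties \cite{FTV} and varieties of lines on cubic fourfolds \cite{SV,FLV}. Its expected consequences for divisors and Chern classes were studied in \cite{V08,Ri,MN}, and those for modified diagonals in \cite{OG,V15}. These results rely on an explicit model of the variety or on a second divisor class. For the very general member of most polarized families neither is available. We treat the whole deformation type.

\begin{theorem}\label{main}
Let $X$ be a complex projective hyper-K\"ahler variety of $K3^{[n]}$ type, $n\ge2$.
\begin{enumerate}
\item $X$ has a multiplicative Chow--K\"unneth decomposition, and $c_i(X)\in\CH^i(X)_{(0)}$ for all $i$.
\item There is a class $c_X\in\CH_0(X)$ of degree one such that every polynomial of degree $2n$ in divisors and Chern classes of $X$ is a multiple of $c_X$.
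\item The correspondence $(\Delta_X-X\times c_X)^{\otimes(2n+1)}$ annihilates the small diagonal of $X^{2n+1}$.
\end{enumerate}
\end{theorem}

Part 2 is the Beauville--Voisin conjecture \cite{V08} for zero-cycles. Part 3 is the vanishing conjectured by O'Grady \cite{OG}.

The proof realizes the generic $X$ as one of infinitely many moduli spaces $M(a)$ of objects in a K3 category, as suggested by Markman and Mehrotra \cite{MM}. By Markman's formula for the diagonal \cite{Ma}, it is enough to show that tautological integrals on $X$, with values in Chow groups, vanish outside the expected degree. Extensions of objects give Lagrangian correspondences between the $M(a)$, and these impose quadratic relations on the integrals. We show that the relations force the vanishing. The idea that extensions define a Lie bracket goes back to Harvey and Moore \cite{HM}. Our formula for it is modeled on Joyce's \cite{J}, and Lemma \ref{detect} adapts the construction of Del Giudice, Di Vecchia and Fubini \cite{DDF}.

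Section 2 constructs the moduli spaces. Section 3 defines the integrals and treats low degrees. Section 4 derives the quadratic relations, and Section 5 solves them.

\subsection{Moduli spaces and their properties}

The Mukai pairing is $(E,E')=-\chi(E,E')$. For a dg category $\A$ we denote by $\Delta\in\A^{op}\otimes\A$ the kernel of the identity functor, and by $E^\vee\boxtimes E'$ the kernel of $\RHom(E,-)\otimes E'$. If $\A$ is smooth and proper with Serre functor $[2]$, there are natural maps
\[
\mathrm{ev}:E^\vee\boxtimes E\to\Delta,\qquad \mathrm{coev}:\Delta\to E^\vee\boxtimes E[2].
\]
An object is \emph{simple} if it has only scalar endomorphisms and no negative self-extensions.

Fix a component $\mathcal V$ of the moduli space of polarized varieties of $K3^{[n]}$ type. For such a variety $H^2=v^\perp$ in the Mukai lattice, with $v^2=2n-2$. Let $N$ be the saturated lattice spanned by $v$ and the polarization. It is positive definite of rank two, and $N$ with the polarization class determines $\mathcal V$ \cite[Theorem 2.1]{Ap}. For a primitive $a\in N$ we put $p_a=a^2/2+1\ge2$ and denote by $H_a$ a generator of $a^\perp\cap N$.

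The lattice $N^\perp$ contains a hyperbolic plane. Choose a primitive $\delta$ in this plane with $\delta^2=-w^2<-2$ for some $w\in N$, and a Hodge structure of K3 type with algebraic part $N\oplus\mathbb Z\delta$. It contains the isotropic class $w+\delta$, so it belongs to a twisted K3 surface $(S,\alpha)$ \cite[Section 2]{Hu}. No algebraic $(-2)$-class is orthogonal to $N$. Hence the projection to $N_{\mathbb R}\cong\mathbb C$ is the central charge of a stability condition on $\A_0=D^b(S,\alpha)$ \cite{Br,HMS}.

Semistable objects of a primitive class $a\in N$ are then stable. By \cite{BM} their moduli space $M_0(a)$ is projective of $K3^{[p_a]}$ type, the Mukai map identifies its $H^2$ with $a^\perp$, and $\pm H_a$ is ample. In particular $M_0(v)$ belongs to $\mathcal V$.

\begin{proposition}\label{setup}
The category $\A_0$ deforms to a smooth proper dg category $\A_R$ over $R=\mathbb C[[\hbar]]$, with Serre functor $[2]$, such that the following holds. Each $M_0(a)$ deforms to a smooth projective $R$-scheme $M_R(a)$, which is open in the space of simple objects of $\A_R$ and carries a twisted universal object. The generic fiber of $M_R(v)$ lies over the generic point of $\mathcal V$.
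\end{proposition}

\begin{proof}
Choose a polarized deformation $X_R$ of $X_0=M_0(v)$ whose generic fiber lies over the generic point of $\mathcal V$. Let $\E$ be the twisted universal object on $X_0$ and put $\Psi=\RHom(\E,-)$. By the description of $H^2(X_0)$, the functor $\Psi$ induces an isomorphism and an injection
\begin{equation}\label{mukai}
HH_{-2}(\A_0)\cong H^2(\O_{X_0}),\qquad HH_0(\A_0)\hookrightarrow H^0(\O_{X_0})\oplus H^1(\Omega_{X_0}).
\end{equation}

We deform the abelian category of twisted sheaves on $S$ together with $\E$ and its gerbe, order by order. Lifts of the category are unobstructed because $HH^3(\A_0)=0$, and they are parametrized by $HH^2(\A_0)$, of dimension $22$. Changing the lift by $\xi$ changes the obstruction to lifting $\E$ by $\xi\cdot\E\in\Ext^2(\E,\E)$ \cite{LV,Lo}.

The relative self-extension sheaves of $\E$ are $\O,T,\O$, so $\Ext^2(\E,\E)/H^2(\O)$ has dimension at most $22$. Suppose that $\xi\cdot\E$ comes from $\beta\in H^2(\O)$, and let $\sigma$ generate $HH_2(\A_0)$. Then $\Psi(\xi\cap\sigma)=\pm\beta\wedge\Psi(\sigma)$ (cf.~\cite[Section 6]{AT}), so $\xi=0$ by \eqref{mukai}. We can therefore move the obstruction into $H^2(\O)$ and remove it by changing the lift of the gerbe. This gives compatible deformations modulo all powers of $\hbar$.

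The Serre functor remains $[2]$ because $HH^1(\A_0)=0$. For an object $E$ given by a section of $X_R$, the twisted line bundle $\det\Psi(E)$ has non-zero weight. So the gerbe is torsion and algebraizes.

The maps $\mathrm{coev}$ and $\mathrm{ev}$, with a generator of $H^{2n-2}(\O_{X_R})$, give
\[
\Delta\to R\Gamma(X_R,\E^\vee\boxtimes\E)[2n]\to\Delta .
\]
Modulo $\hbar$ the composite is the pairing of this generator with the image of $HH_{-2}(\A_0)$, so it is invertible. Let $\mathcal G$ be a twisted generator on $X_R$, and put $G=R\Gamma(\E\otimes\mathcal G)$. The diagonal of $X_R$ is built from $\mathcal G^\vee\boxtimes\mathcal G$ by finitely many cones and retracts, so $\Delta$ is built in the same way from $G^\vee\boxtimes G$. Thus the limit $\A_R$ of the categories of perfect objects is smooth and proper. Grothendieck's existence theorem for families of its objects follows from the one for perfect complexes.

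Let $E$ be stable of class $a$, and let $o\in\Ext^2(E,E)=HH_{-2}(\A_0)$ be an obstruction to deforming it over an Artinian $R$-algebra. The image of $o$ under \eqref{mukai} is the obstruction for $\det\Psi(E)$. It vanishes, because the twisted line bundles attached to $v$ and $H_v$ both lift. So the space of simple objects \cite{TV} is smooth over $R$ along $M_0(a)$.

Its completion along $M_0(a)$ is polarized by the determinant bundle of a lifted object of class $\pm H_a$. Hence it algebraizes, together with its universal object. The classifying map of the resulting $M_R(a)$ is \'etale and a monomorphism along the special fiber, and so everywhere by properness.
\end{proof}

From now on $\A$ and $M(a)$ are the geometric generic fibers, and we identify their ground field with $\mathbb C$. The variety $M(v)$ has Picard rank one. We have $HH^{<0}(\A)=0$ and $HH^0(\A)=\mathbb C$, and $HH_*(\A)$ is even of dimension $24$.

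Fix $a$, write $M=M(a)$ and $p=p_a$, and let $\E$ be the universal object. Consider $\R=\RHom(\E_1,\E_2)$ on $M\times M$. Off the diagonal it is a bundle of rank $2p-2$ in degree one. Near a point of the diagonal it is a complex
\[
\O\xrightarrow{\ s\ }V\xrightarrow{\ s'\ }\O,\qquad \operatorname{rank}V=2p,
\]
and the components of each of $s,s'$ generate the ideal $I$ of the diagonal. For a complex of this shape, \cite[Lemma 4]{Ma} (see also \cite{MZ}) gives
\begin{equation}\label{diagonal}
\Delta_M=c_{2p}(-\R)\quad\text{in }\CH^{2p}(M\times M).
\end{equation}
Put $\mathcal L=\det\RHom(E_0,\E)$ for a fixed $E_0\in M$. The next lemma is a form of Cramer's rule for $\R$.

\begin{lemma}\label{cramer}
The $\mathfrak S_{2p-1}$-equivariant object $\mathcal K=R\Gamma\bigl(M,\mathcal L\otimes\E^\vee\boxtimes\E^{\boxtimes(2p-1)}\bigr)$ is isomorphic to the induced object $\Ind(\Delta\boxtimes\Pi)$ for some $\mathfrak S_{2p-2}$-equivariant object $\Pi$ of $\A^{\otimes(2p-2)}$.
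\end{lemma}

\begin{proof}
Put $V_k=\wedge^kV/s\wedge(\wedge^{k-1}V)$. By exactness of the Koszul complex, $V_k$ is reflexive for $k\le2p-2$ and $V_{2p-1}\cong I$. For $k<2p$ there are local triangles $\Sym^{k-1}\R[-2]\to\Sym^k\R\to V_k[-k]$. So $\Sym^k\R$ has no cohomology below degree $k$, and
\[
0\to\mathcal H^k(\Sym^k\R)\to V_k\to\mathcal H^{k-1}(\Sym^{k-1}\R)\to\mathcal H^{k+1}(\Sym^k\R)\to0
\]
is exact. For $k=2p-2$ the first term is reflexive of rank one. It is therefore $\mathcal D=(\det\R)^{-1}=\mathcal L_1\otimes\mathcal L_2^{-1}$, and we get $\epsilon:\mathcal D\to\Sym^{2p-2}\R[2p-2]$. For $k=2p-1$ the first term vanishes, and multiplication by $\epsilon$ identifies $\mathcal D\otimes\mathcal H^2(\R)=\mathcal D/I\mathcal D$ with the last term.

By Serre duality the equivariant endomorphisms of $\mathcal K$ form the space
\[
\Hom\bigl(\mathcal D\otimes\R,\Sym^{2p-1}\R[2p-2]\bigr).
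\]
The source lies in degrees $\le2$ and the target in degrees $\ge2$. So this space is one-dimensional, spanned by multiplication by $\epsilon$.

In the same way $\epsilon$ is a map $\mathcal P\to\mathcal P[-2]$, where $\mathcal P=R\Gamma(\mathcal L\otimes\E^{\boxtimes(2p-2)})$. The composite
\[
\mathcal K\xrightarrow{\mathrm{ev}}\Ind(\Delta\boxtimes\mathcal P)\xrightarrow{\ \epsilon\ }\Ind(\Delta\boxtimes\mathcal P)[-2]\xrightarrow{\mathrm{coev}}\mathcal K
\]
is a non-zero multiple of multiplication by $\epsilon$, since $\mathrm{coev}\circ\mathrm{ev}$ corresponds to the identity of $\R$. Thus $\mathcal K$ is an indecomposable summand of $\Ind(\Delta\boxtimes\mathcal P)$.

By the Krull--Schmidt theorem it remains to see that $\Ind(\Delta\boxtimes-)$ preserves indecomposability. The functor $\Delta\boxtimes-$ does, since $HH^*(\A)$ is $\mathbb C$ plus a nilpotent ideal in positive degrees. Also, different summands of the induced object have no common indecomposable summand. Otherwise we would have $E\boxtimes\Pi'\cong\Pi''\boxtimes E$ for fixed non-zero $\Pi',\Pi''$ and all $E$. Pairing all factors but the first with a generator would then show that any two simple objects differ by a shift.
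\end{proof}

\subsection{Descendents}

We use Chow motives with $\CH^i(Y)=\Hom(\one,\h(Y)(i))$. For $Y$ smooth and projective, $K_0(\A_Y)$ is the rational Grothendieck group of families of objects over $Y$.

\begin{proposition}\label{motive}
There are a smooth projective surface $\Sigma$, possibly disconnected, a summand $\tH$ of $\h^2(\Sigma)(1)$ with a non-degenerate symmetric form, and natural $K_0(Y)$-linear isomorphisms
\[
\phi=(\phi_i):K_0(\A_Y)\to\bigoplus_{i\ge0}\Hom(\one,\tH\otimes\h(Y)(i))
\]
such that
\begin{equation}\label{ext}
-\mathrm{ch}\,\RHom(E,E')=\sum_{i,l}(-1)^i\bigl(\phi_i(E),\phi_l(E')\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Take $B\in M(H_a)$ and pair $2p-2$ factors of $\mathcal K$ with $B$. Lemma \ref{cramer} gives
\begin{equation}\label{surface}
\bigl[R\Gamma(\mathcal L\otimes\RHom(B,\E)^{\otimes(2p-2)}\otimes\E^\vee\boxtimes\E)\bigr]=c[\Delta]+[B^\vee\boxtimes B']
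\end{equation}
for an integer $c$ and an object $B'$. The complex $\RHom(B,\E)$ has rank zero and first Chern class $\pm H_a$. Pairing the two remaining factors with $B$ gives $\pm\int H_a^{2p}=(2p-1)c\,\chi(B,B)$, so $c\ne0$.

The power of $\RHom(B,\E)$ in \eqref{surface} is a rational combination of sheaves supported in dimension at most two. So $K_0(\A_Y)$ is naturally the summand of $\CH^*(\Sigma\times Y)$ cut out by an idempotent $e\in\CH^*(\Sigma\times\Sigma)$, for some surface $\Sigma$.

By \cite{Mur}, $\h(\Sigma)$ is a sum of twists of $\h^0,\h^1,\h^2$. Grade $\CH^*(\Sigma\times\Sigma)$ by giving $\Hom(\one,\h^i\otimes\h^l(k))$ the degree $k-(i+l)/2$. Composition respects this grading. Negative degrees require $k\le1$, and these groups vanish. Hence $e$ is conjugate to its degree zero part. The odd part of the image of the latter is a summand of a motive $\h^1$ and has no cohomology, so it is zero. The even part is $\tH$. We add copies of $\mathbb P^2$ to $\Sigma$ to accommodate its summands $\one$.

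By Riemann--Roch and Serre duality, \eqref{ext} holds for a form $Q=Q_0+Q_1+Q_2$, where $Q_j:\tH^{\otimes2}\to\one(j)$ and $Q_j^t=(-1)^jQ_j$. By \eqref{surface}, a class $E$ is recovered naturally from $\RHom(\E,E)$ and $\RHom(B,E)$. So $Q$ is non-degenerate, and hence so is $Q_0$. Replacing $\phi$ by $(Q_0^{-1}Q)^{1/2}\phi$ removes $Q_1$ and $Q_2$.
\end{proof}

The map $\phi$ is not unique. If $W:\tH\to\tH(j)$ with $j>0$ satisfies $W^t=(-1)^{j+1}W$, we may replace $\phi$ by $e^{-W}\phi$. We call this a \emph{change of gauge}.

\begin{notation}
A morphism $\one\to\tH^{\otimes m}(j)$ is a \emph{tensor of weight $j$}. Weights add under products and contractions. We write tensors as if $\tH$ were a quadratic vector space. A ``vector'' in a summand of $\tH$ is a dummy variable, and each formula stands for an equality of morphisms of motives.

Put $\phi(u)=a+\phi_1u+\phi_2u^2+\cdots$. Let $\D_a$ be the algebra of polynomials in $\phi_1\in a^\perp$ and $\phi_2,\phi_3,\ldots\in\tH$, with $\deg\phi_i=i$. We identify it with the algebra of polynomial functions of $\phi(u)$ invariant under multiplication by $e^{zu}$. Its elements, the \emph{descendents}, can therefore be evaluated on twisted families. For $P\in\D_a$ the integral $\int_{M(a)}P$ is a tensor of weight $\deg P-2p_a$. By \eqref{ext}, the Chern class $c_i(M(a))$ is a descendent of degree $i$.
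\end{notation}

On polynomial functions on a non-degenerate summand of positive dimension, the quadratic form $q$, the Laplacian and the Euler operator satisfy the usual $\mathfrak{sl}_2$ relations. So multiplication by $q$ is split injective, and we may invert $q$. A function $f/q^k$ with zero gradient is constant, as one sees by applying the Laplacian $k$ times to $f$.

Let $U$ be a family over $\Sigma$ such that $\phi(U)$ is a non-zero multiple of the inclusion of $\tH$. Let $k_1+\dots+k_s=2p-1$ with $k_i>0$. Over $\Sigma^{s+1}$, pair the first factor of $\mathcal K$ with the zeroth copy of $U$, and $k_i$ further factors with the $i$-th copy. Take the trace of the permutation with these cycles. The trace of a $k$-cycle on a $k$-th tensor power is the Adams operation $\psi^k$. On an induced object only fixed points contribute. So Lemma \ref{cramer} gives, for $\gamma_i\in\tH$,
\begin{equation}\label{ward}
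\int_{M}\mathrm{td}(M)\,(\gamma_0,\phi(-1))\prod_{i=1}^s(\gamma_i,\phi(k_i))=\sum_{i:\,k_i=1}(\gamma_0,\gamma_i)\,\Pi\bigl((\gamma_l,k_l)_{l\ne i}\bigr).
\end{equation}
Here $\Pi$ is multilinear in the $\gamma_l$ and symmetric in the pairs $(\gamma_l,k_l)$.

\begin{proposition}\label{low}
\begin{enumerate}
\item For $\gamma\in a^\perp$ we have $\int_{M(a)}(\gamma,\phi_1)^{2p}=c\,(\gamma,\gamma)^p$ with $c\in\mathbb Q_{>0}$.
\item We have $\tH=N_{\mathbb Q}\oplus t$ orthogonally, where $\dim t=22$ and $\Hom(\one,t)=0$.
\item If $\deg P<2p$, then $\int_{M(a)}P=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the weight zero part of \eqref{ward} with all $k_i=1$, $\gamma_i=\gamma$ and $\gamma_0\in a^\perp$. It says that the gradient of $\int(\gamma,\phi_1)^{2p}$ is a multiple of $\gamma$. By Euler's formula the quotient by $(\gamma,\gamma)^p$ has zero gradient. This proves part 1, and $\gamma=H_a$ shows that $c>0$.

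Let $t$ be the complement of $v$ and $H_v$. Part 1 shows that $\phi_1$ embeds $v^\perp$ as a summand of $\h(M(v))(1)$. Since $M(v)$ has Picard rank one, part 2 follows.

Suppose that part 3 fails in weight $j<0$. Among the monomials of degree $2p+j$ with non-zero integral, choose one with the largest number $m$ of factors from $t$. If $m+2$ of the $\gamma_i$ lie in $t$, the left side of \eqref{ward} has no part of weight $j$. Set $\gamma_0$, and all $\gamma_i\in t$ with $k_i=1$, equal to one variable $\tau\in t$, and cancel $(\tau,\tau)$. We find that $\Pi$ has no part of weight $j$ when $m$ of its arguments lie in $t$. Hence the left side of \eqref{ward} has no part of weight $j$ when $\gamma_0=a$ and $m$ of the other $\gamma_i$ lie in $t$.

Now $g=(a,\phi(1))/a^2$ is $1$ plus terms of degree at least two. The part of degree $i$ of $(\gamma,\phi(k))g^{-k}$ is therefore a polynomial in $k$ with leading term $k^i(\gamma,\phi_i)$. By finite differences, a combination of the products $(\gamma,\phi(k))g^{i-k}$, $0\le k\le i$, has lowest term $(\gamma,\phi_i)$. Multiply these combinations over the factors of our monomial, and multiply by $g^{-j-1}$. We obtain a combination of integrands of \eqref{ward} with $\gamma_0=a$ whose lowest term is that monomial. Its integral thus vanishes, a contradiction.
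\end{proof}

Since $\Hom(\one,t^{\otimes m}(j))\subset\CH^{m+j}(\Sigma^m)$, we also have the following.
\begin{itemize}
\item[($\star$)] \emph{A tensor of weight $j$ with fewer than $j$ indices in $t$ vanishes.}
\end{itemize}

\subsection{Relations from extensions}

\begin{construction}
Let $\tau$ be a variable in $t$ and put $q=(\tau,\tau)$. A \emph{function of $\tau$} is a formal sum, over weights $\ge0$, of tensor-valued polynomials in $\tau$ and $q^{-1}$. We extend scalars to $\mathbb C$ when convenient. A \emph{state} for $a$ is a linear form on $\D_a$ with such values. Its component of \emph{level} $\ell$ is its restriction to degree $\ell$. For $P\in\D_a$ we put $(Px)(Q)=x(PQ)$.

Let $e^a$ be evaluation at $\phi=a$, and let $\gamma e^a$ be the derivative there in the direction $\gamma u$. These states have levels $0$ and $1$, and the second depends only on $\gamma$ modulo $a$. Put
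\[
\Omega_a(Q)=\int_{M(a)}e^{(\tau,\phi_1)}Q,\qquad F_a=\Omega_a(1),\qquad Z_a=\Omega_a/F_a .
\]
The weight $j$ part of $Z_a(Q)$ is homogeneous of degree $j-\deg Q$ in $\tau$. Let
\[
m_a=Z_a(\phi_1),\qquad G_a=Z_a(\phi_1\otimes\phi_1)-m_a\otimes m_a .
\]
By Proposition \ref{low} their weight zero parts are $2p_a\tau/q$ and $2p_a\mathsf r/q$, where $\mathsf r$ is the reflection of $a^\perp$ in $\tau$. For $\gamma\in a^\perp$ put $Y_a(\gamma)=(G_a^{-1}\gamma,\phi_1-m_a)Z_a$. Then
\[
Z_a=e^a+\cdots,\qquad Y_a(\gamma)=\gamma e^a+\cdots,\qquad \partial_\gamma Z_a=Y_a(G_a\gamma)\quad(\gamma\in t),
\]
where the dots denote higher levels.

For states $x,y$ for $a,b$, define a state for $a+b$ by
\begin{align*}
[x,y](Q)&=\Res_z\,(x\otimes y)\bigl(\mathsf c(\phi,\phi';z)\,Q(\phi+e^{zu}\phi')\bigr),\\
\mathsf c(\phi,\phi';z)&=z^{-(a,b)}\exp\sum_{i+l>0}(-1)^l(i+l-1)!\,(\phi_i,\phi'_l)z^{-i-l}.
\end{align*}
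Here $\Res_z$ is the coefficient of $z^{-1}$. The bracket of levels $\ell$ and $\ell'$ has level $\ell+\ell'+(a,b)-1$. The level zero part of $[\dots[x_1,x_2],\dots,x_s]$ is
\begin{equation}\label{word}
\langle x_1,\dots,x_s\rangle=\Res_{z_2}\cdots\Res_{z_s}(x_1\otimes\dots\otimes x_s)\prod_{i<l}\mathsf c(\phi^i,\phi^l;z_l-z_i),
\end{equation}
with $z_1=0$ and the expansion $|z_2|\ll\dots\ll|z_s|$.
\end{construction}

\begin{proposition}\label{triangle}
Fix a primitive $a$ and integers $k,L$. Consider the $b$ with $(a,b)=k$ such that $b$ and $c=a+b$ are primitive. For all but finitely many of them the following holds. If $P\in\D_a$ and $P'\in\D_b$ have degrees $i,i'\le L$, then
\[
[P\Omega_a,P'\Omega_b]=\sum_{j\ge0}P_j\,\Omega_c\quad\text{in levels}\le L,
\]
where $P_j\in\D_c$ has degree $i+i'+k-1-j$ and constant coefficients of weight $j$.
\end{proposition}

\begin{proof}
Suppose that the phases on the special fiber satisfy $\varphi(a)<\varphi(b)<\varphi(a)+1$. The other case is the same with all arrows reversed. Denote objects of the three classes by $A,B,C$. Let
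\[
\Gamma=\mathbb P\Hom(B,A[1])\to M_R(a)\times M_R(b),\qquad \Gamma'=\mathbb P\Hom(A,C)\to M_R(a)\times M_R(c).
\]
Both parametrize exact triangles $A\to C\to B$. They share the open subscheme $\Gamma^\circ$ where all three objects lie in the moduli spaces.

By stability and Serre duality, $\RHom(B,A[1])$ and $\RHom(A,C)$ have amplitude $[0,1]$. So $\Gamma$ and $\Gamma'$ are zero loci in projective bundles, with virtual classes of dimension $d=p_a+p_b+p_c$. On $\Gamma^\circ$ both virtual tangent bundles have the class
\[
3\O-\RHom(A,A)-\RHom(B,B)-\RHom(B,A).
\]
A virtual class depends only on the scheme and on this class \cite{Si}, so the two agree on $\Gamma^\circ$.

We claim that the images of $\Gamma\setminus\Gamma^\circ$ and $\Gamma'\setminus\Gamma^\circ$ in their bases have fiber dimension at most $d-\kappa(b)$ over $R$, where $\kappa(b)\to\infty$. By properness it suffices to check this on the special fiber.

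Let $C$ be a non-split extension which is not stable, and let $C_1,\dots,C_s$ be the stable factors of its Harder--Narasimhan factors. Their phases lie strictly between $\varphi(a)$ and $\varphi(b)$, since otherwise the extension would split. So their classes project to $c_i=\mu_ia+\lambda_ib\in N$ with $\mu_i,\lambda_i>0$ and $\sum\mu_i=\sum\lambda_i=1$. Moreover $\lambda_i\ge1/|\det(a,b)|$. The moduli spaces of the $C_i$ have total dimension at most
\[
\sum_i(c_i^2+2)\le 2p_c+2|k|-(s-1)\Bigl(\frac{b^2}{|\det(a,b)|}-2\Bigr),
\]
and $b^2/|\det(a,b)|\to\infty$. Mukai's two-form on the base of a family is additive in exact triangles. So the tuples $(A,B,C_1,\dots,C_s)$ form isotropic subvarieties of the product of the moduli spaces, with the signs of the forms reversed on the $C_i$. They have at most half its dimension, which proves the claim for $\Gamma$. For $\Gamma'$, apply the same argument to the extension $C\to B\to A[1]$.

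Return to the generic fiber. Extend the virtual class of $\Gamma^\circ$ to its closure in $\Gamma\times\Gamma'$. Represent the result by a rational combination $T$ of smooth projective varieties whose images meet $\Gamma^\circ$. On $T$ we have
\[
(\tau,\phi_1(C))=(\tau,\phi_1(A))+(\tau,\phi_1(B)).
\]
Indeed, the difference is a codimension two cycle on $\Sigma\times T$ which vanishes over $\Gamma^\circ$. It therefore comes from divisor classes on products $\Sigma\times T'$, and these have no $t$-component because $\Hom(\one,t)=0$.

Push a descendent of degree at most $2L$ forward to $M(a)\times M(b)$, once from $T$ and once from $[\Gamma]^{vir}$. The results are cycles on $M(a)\times M(b)\times\Sigma^m$, with $m\le2L$, which agree away from the image of $\Gamma\setminus\Gamma^\circ$. For large $\kappa(b)$ they are equal for dimension reasons. The same holds for $\Gamma'$. The projective bundle formula and \eqref{ext} now give
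\[
\pm[P\Omega_a,P'\Omega_b](Q)=\int_Te^{(\tau,\phi_1(C))}P(A)P'(B)Q(C)=\int_{M(c)}e^{(\tau,\phi_1)}P''Q,
\]
where $P''$ is the push-forward of $P(A)P'(B)\cap[\Gamma']^{vir}$. The push-forward to $M(a)\times M(c)$ is a descendent of degree $i+i'+k-1+2p_a$. Integrate it over $M(a)$ and use Proposition \ref{low}(3).
\end{proof}

To iterate this we need enough primitive vectors. Let $\nu$ be the greatest common divisor of the pairings on $N$, and let $d_0$ be the discriminant of $N(1/\nu)$. Call $c$ \emph{good} if $(c,N)=\nu\mathbb Z$. Let $K$ be the set of non-zero integers $\nu k$ such that $k$ is divisible by every prime dividing $d_0$, and by no prime $r\le3$ with $r\nmid d_0$. Call $a,b$ an \emph{edge} if $a$ and $b$ are primitive, $a\pm b$ are good, and $(a,b)\in K$.

\begin{lemma}\label{edges}
Let $a$ be good and let $k\in K$, $|k|\ne a^2$. Then the $b$ which form an edge with $a$ and satisfy $(a,b)=k$ contain an infinite arithmetic progression. If $a$ is only primitive, this holds for infinitely many $k>0$.
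\end{lemma}

\begin{proof}
We may assume $\nu=1$. The conditions on $b$ are congruences modulo primes $r$, and they are automatic unless $r$ divides $k(a^2-k)(a^2+k)$. If $r\mid d_0$, take $b$ non-zero in the radical modulo $r$. Otherwise $b$ must avoid $0$ and $\pm a$ on the line $(a,b)=k$. This is possible for $r\ge5$. It is possible for $r\le3$, because then the line meets $\mathbb F_ra$ at most once.

If $a$ is only primitive, choose $b$ first, modulo the primes dividing $6d_0$. For $r\mid d_0$ take $b\ne0$ with exactly one of $a,b$ in the radical. For the other primes take $(a,b)\ne0$ and $b\notin\mathbb F_ra$. Lift $b$ so that $k=(a,b)$ is large, and treat the remaining primes as before.
\end{proof}

\begin{definition}
A \emph{chain} is a sequence $a_1,\dots,a_s$ such that each pair $a_1+\dots+a_{i-1},\,a_i$ is an edge, whose pairing $k_i$ is positive for $1<i<s$. It is \emph{general} if each $a_i$, $i\ge2$, avoids a finite set depending on the preceding terms. A set $\mathcal S$ of primitive vectors is \emph{saturated} if, for each $a\in\mathcal S$ and $k\in K$, all but finitely many edges $a,b$ with pairing $k$ satisfy $b\in\mathcal S$, and also $a+b\in\mathcal S$ when $k>0$.
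\end{definition}

Fix $a_1$, a value $k_2$ allowed by Lemma \ref{edges}, and the other $k_i\in K$. The chains with these data are Zariski dense in the corresponding tower of affine lines in $N_{\mathbb C}$. A general chain which starts in a saturated set has all its terms in that set.

\begin{lemma}\label{relations}
Consider a general chain. Let $x_1=PZ_{a_1}$, where $\deg P\le d$ and the coefficients of $P$ are functions of $\tau$. For $i\ge2$ let $x_i$ be $Z_{a_i}$ or $Y_{a_i}(\gamma_i)$, and put $\epsilon_i=0$ or $1$ accordingly. Let $D=d+\sum_{i\ge2}(k_i-1+\epsilon_i)$.
\begin{enumerate}
\item If $D<0$, then $\langle x_1,\dots,x_s\rangle=0$.
\item If $D=0$, then $\langle x_1,\dots,x_s\rangle=C\Phi$, where $\Phi=F_{a_1+\dots+a_s}/\prod F_{a_i}$. Here $C$ is obtained by contracting the degree $d$ part of $P$ and the vectors $G_{a_i}^{-1}\gamma_i$ with a constant tensor of weight zero.
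\end{enumerate}
\end{lemma}

\begin{proof}
Iterate Proposition \ref{triangle}. The bracket of the first $i$ states is needed only up to level $d-D+\sum_{2\le l\le i}(k_l-1+\epsilon_l)$. So, given $d$ and $D$, the finite set to be avoided by $a_i$ does not depend on the rest of the chain.
\end{proof}

These relations can detect any state.

\begin{lemma}\label{detect}
Let $x\ne0$ be a state of level $\ell$ for a primitive $a$. There are $k_2,\dots,k_s$ such that a general chain with these pairings, starting at $a$, has the following properties.
\begin{enumerate}
\item $\langle x,y_2,\dots,y_s\rangle\ne0$ for some $y_i$ of the form $e^{a_i}$ or $\gamma_ie^{a_i}$. If $x$ kills all monomials with a factor from $t$, we may take $\gamma_i\in N$.
\item For another such choice, with $\gamma_i=\tau$ or $\gamma_i\in N$, the value $\langle e^a,y_2,\dots,y_s\rangle$ is a non-zero number times a power of $q$.
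\end{enumerate}
\end{lemma}

\begin{proof}
The expression \eqref{word} is polynomial in the $a_i$, so it suffices to check one complex point. Choose an isotropic $\eta\in N_{\mathbb C}$ with $(a,\eta)=1$. Take
\[
a_i=k_i\eta,\quad\gamma_i\in t\oplus\mathbb Ca\quad(1<i<s),\qquad a_s=a+\beta\eta,\quad\gamma_s=\eta .
\]
Let $\epsilon_i$ be the level of $y_i$. The condition $\ell+\sum(k_i-1+\epsilon_i)=0$ determines $k_s$, and then
\[
\beta=1-\ell-\epsilon_s-a^2+\sum_{1<i<s}(1-\epsilon_i-2k_i).
\]

As coordinates on $\D_a$ we use the slice $(\eta,\phi_1)=0$, and we discard degrees above $\ell$. Let $\Lambda$ be the local algebra generated by the $(\eta,\phi_i)$, $i\ge2$. Call the remaining variables $(\gamma,\phi_i)$, with $\gamma\in t\oplus\mathbb Ca$ and $i\ge1$, \emph{transverse}. Put $\psi(z)=\sum_{i\ge1}(i-1)!\,\phi_iz^{-i}$ and $\xi=(\eta,\psi)$, and define
\[
f_k=e^{(1-2k)\xi(1)}\Res_z\frac{e^{k\xi(z)}}{z^k(1-z)^k},\qquad
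g_k(\gamma)=e^{-2k\xi(1)}\Res_z\frac{e^{k\xi(z)}(\gamma,\psi'(z))}{z^k(1-z)^k}.
\]

Let $x'=e^{(a,\psi(1))}x$, and let $m$ be the least transverse degree in which $x'\ne0$. Take $\epsilon_i=1$ for exactly $m$ indices $1<i<s$. By homogeneity we may put $z_s=1$ in \eqref{word}. The terms where one of these $\gamma_i$ is paired with some $a_l$ or $\gamma_l$ have transverse degree below $m$, so $x'$ kills them. Hence
\begin{equation}\label{ddf}
\langle x,y_2,\dots,y_s\rangle=x'\Bigl(\upsilon\prod_{\epsilon_i=1,\ i<s}g_{k_i}(\gamma_i)\prod_kf_k^{n_k}\Bigr).
\end{equation}
Here $\upsilon$ is a unit of $\Lambda$ depending only on $\epsilon_s$, and $n_k$ counts the $i<s$ with $\epsilon_i=0$ and $k_i=k$.

The numbers $r_k(i)=\Res_z z^{-k-i}(1-z)^{-k}$ satisfy
\[
\frac{r_k(i)}{r_k(0)}=\prod_{l=0}^{i-1}\frac{2k+l-1}{k+l}.
\]
This function of $k$ has a pole at $k=1-i$, which those with smaller $i$ do not have. The coefficient of $(\eta,\phi_i)$ in $\log f_k$ is $(i-1)!\,(kr_k(i)/r_k(0)+1-2k)$. The coefficient of $(\gamma,\phi_i)$ in $g_k(\gamma)$ is $-i!\,r_k(i+1)$. By Nakayama's lemma, finitely many $f_k$ with $0<k\in K$ generate $\Lambda$, and the $g_k(\gamma)$ generate the $\Lambda$-module spanned by the transverse variables.

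So we can choose the factors $g_{k_i}$ in such a way that \eqref{ddf}, divided by $\prod r_k(0)^{n_k}$, is a non-zero polynomial in the $n_k$. It is then non-zero for some arbitrarily large $n_k$ in any given congruence classes. The numbers $k-1$, $k\in K$, generate a subgroup of index at most two in $\mathbb Z$. So these classes and $\epsilon_s$ can be chosen to make $k_s\in K$. We put first a factor $f_k$ with $k$ allowed by Lemma \ref{edges}. This proves part 1.

For part 2, keep the chain and insert $\ell+m+\epsilon_s$ vectors: an even number of copies of $\tau$ before the last place, and $\eta$ in the last place if parity requires it. Up to sign the result is a power of $q$ times a sum, over the pairings of the $\tau$'s, of residues of $\prod z_i^{-k_i}(1-z_i)^{-k_i}\prod(z_l-z_i)^{-2}$. All these residues are positive.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

The theorem follows quickly from the next statement.

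\begin{proposition}\label{homogeneous}
After a change of gauge, $\int_{M(v)}P=0$ for all descendents $P$ of degree different from $2n$.
\end{proposition}

\begin{proof}
Negative weights vanish by Proposition \ref{low}. Let $j\ge1$. Suppose that $\mathcal S\ni v$ is a saturated set such that the integrals on $M(a)$, $a\in\mathcal S$, vanish in weights $1,\dots,j-1$. For $j=1$ we take all primitive vectors. We prove the same in weight $j$. The set $\mathcal S$ and the gauge will change only for $j\le2$. A dot denotes the part of weight $j$, and an index $i$ abbreviates $a_i$.

We shall use chains $a_1,a_2,a_3$ with pairings $k,-k$. Put $\sigma=(a_2,a_3)$ and $(z_1,z_2,z_3)=(0,z,1)$. The numbers $C_{il}=\Res_z z^{-k}(1-z)^{-\sigma}(z_l-z_i)^{-2}$ are
\begin{equation}\label{binomials}
C_{12}=\binom{\sigma+k}{k+1},\qquad C_{13}=\binom{\sigma+k-2}{k-1},\qquad C_{23}=\binom{\sigma+k}{k-1}.
\end{equation}

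\smallskip
\emph{Step 1: for $a\in\mathcal S$ we have $\dot G_a=0$, and $\dot m_a$ is a constant $w_a\in t$, zero if $j\ge2$.}

Take such a chain with $a_1=a$ and $k>(a^2)^2$. Let $B_{il}(\gamma,\gamma')$ be the value of \eqref{word} on $\gamma e^{a_i}$, $\gamma'e^{a_l}$ and the level zero state in the remaining place. It equals $-C_{il}(\gamma,\gamma')$ on $t$, and it has no terms mixing $t$ and $N$.

When the three vectors are proportional, $B_{il}=-C_{il}(\ ,\ )$ on all of $a^\perp$, and $\sigma=-k^2/(a^2+k)$ is not an integer. So $C_{il}$ and $B_{il}(H_i,H_l)$ are non-zero for a general chain. We also arrange that $a_1^2a_2^2$ is not a square. This is possible because, along a progression of $a_2$'s, it is a quadratic polynomial with distinct roots.

Lemma \ref{relations}(2) says that $G_iB_{il}G_l$ is $\Phi$ times a tensor of weight zero. Writing $\dot G_i=2p_ig_i/q$, we get
\begin{equation}\label{conformal}
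g_iB_{il}\,\mathsf r+\mathsf r\,B_{il}\,g_l=\lambda B_{il}\qquad(i\ne l)
\end{equation}
with one scalar function $\lambda$. On $t$ these equations give $g_1=g_2=g_3$ and $g_1\mathsf r+\mathsf rg_1=\lambda$.

On $t$ we have $\dot G_a=\nabla^2f$, where $f$ is the weight $j$ part of $\log F_a$ and has degree $j$. Use $(\nabla^2f)\tau=(j-1)\nabla f$, and determine $\lambda$ by evaluating at $\tau$. This gives
\[
q\nabla^2f=(j-1)(\tau\otimes\nabla f+\nabla f\otimes\tau-jf\cdot\mathrm{id}).
\]
For $j=1$ it says $\nabla^2f=0$. Let $j\ge2$. The trace gives $q\operatorname{tr}\nabla^2f=-20j(j-1)f$. The divergence then shows that $20(j^2-1)\nabla f$ is a multiple of $\tau$. So $q\nabla f=jf\tau$ and $q\operatorname{tr}\nabla^2f=j(j+20)f$, which forces $f=0$. In both cases $\lambda=0$.

The $(H_i,H_l)$ entries of \eqref{conformal} say that the diagonal $H$-entries of $g_1,g_2,g_3$ have pairwise sums zero. So they vanish. Now scale $H_1,H_2$ to unit length and write $B_{12}=-C_{12}(\mathrm{id}_t\oplus\beta)$. The number $\beta$ is irrational, since $H_1^2H_2^2$ equals $a_1^2a_2^2$ up to squares before the scaling. The mixed entries read
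\[
\beta g_1H_1+\mathsf rg_2H_2=0,\qquad \mathsf rg_1H_1+\beta g_2H_2=0 .
\]
Thus $g_1H_1=0$ and $\dot G_a=0$. So $\dot m_a$ has zero gradient, and the rest follows from ($\star$).

\smallskip
\emph{Step 2: the first non-zero terms are constant.}

If $\dot Z_a=0$ for all $a\in\mathcal S$, then $w_a=0$ and $\dot F_a=0$, and we are done. Otherwise let $\rho\ge1$ be minimal such that, for some $a\in\mathcal S$, the level $\rho$ part $\theta_a$ of $\dot Z_a$ or the level $\rho+1$ part $\theta_a(\gamma)$ of $\dot Y_a(\gamma)$ is non-zero. We use the following principle.

\begin{itemize}
\item[($\star\star$)] \emph{Let $a\in\mathcal S$ and $x=PZ_a$. Suppose that $\deg P\le d$, that $P$ has no weights $1,\dots,j-1$, and that $\deg\dot P<d$. Suppose that the weight zero part of $x$ vanishes below level $\ell_0$, and that $\dot x$ vanishes below level $\ell$. If $d\le\ell<\ell_0+\rho$, then $\dot x$ vanishes in level $\ell$.}
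\end{itemize}

Indeed, suppose not, and apply Lemma \ref{detect} to the level $\ell$ part of $\dot x$. Replace each $y_i$ by the corresponding $x_i=Z_i$ or $Y_i(\gamma_i)$. Part 2 of that lemma and Lemma \ref{relations}(2) give $\dot\Phi=0$. Since $D=d-\ell\le0$, Lemma \ref{relations} shows that $\langle x,x_2,\dots,x_s\rangle$ has no part of weight $j$. On the other hand, the terms containing some $\dot x_i$ have level at least $\ell_0+\rho-\ell>0$. So this part equals $\langle\dot x,y_2,\dots,y_s\rangle\ne0$, a contradiction.

The identity $\partial_\gamma Z_a=Y_a(G_a\gamma)$ gives $\nabla\theta_a=0$. Applying ($\star\star$) to $x=\partial_{\gamma'}Y_a(\gamma)$, with $d=\ell_0=2$ and $\ell=\rho+1$, gives $\nabla\theta_a(\gamma)=0$. Both $\theta_a$ and $\theta_a(\gamma)$ have degree $j-\rho$ in $\tau$. Hence $\rho=j$, and both are constant.

\smallskip
\emph{Step 3: we have $j\le2$, and $\theta_a,\theta_a(\gamma)$ are the first order variations of $e^a,\gamma e^a$ under $\phi\mapsto(1+A_au^j)\phi$, for an endomorphism $A_a$ of $\tH$ of weight $j$.}

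Let $j=1$. Define $A_a(a)=w_a$, and $A_a(\gamma)=\theta_a(\gamma)(\phi_2)$ for $\gamma\in a^\perp$. We must check that $\theta_a(\gamma)(\phi_1\otimes\phi_1)=w_a\otimes\gamma+\gamma\otimes w_a$. This means that $Z_a((\phi_1-m_a)^{\otimes3})$ has no part of weight one. Its components with an index in $t$ are derivatives of $G_a$, so they have none. The remaining component gives a constant scalar of weight one in $\theta_a(H_a)$, which vanishes by ($\star$).

Let $j\ge2$, and let $P$ be a monomial of degree $e$ with $1\le e\le j/2$. Applying ($\star\star$) to $PZ_a$ with $\ell=j-e$ gives $P\theta_a=0$. So $\theta_a$ is determined by its value on $\phi_j$, which is zero by ($\star$).

Next apply ($\star\star$) to $PY_a(\gamma)$ with $d=e+1$ and $\ell=j+1-e$. For $e=1$ we first subtract a constant multiple of $Z_a$ to get $\ell_0=1$. We find $P\theta_a(\gamma)=0$. So $\theta_a(\gamma)$ can be non-zero only on $\phi_{j+1}$, and on $\phi_e\otimes\phi_e$ with $2e=j+1$.

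By ($\star$) the first case requires $j=2$, and it then defines $A_a:t\to t$. The second requires $j=3$ and $\gamma\in t$. But for $j=3$, ($\star\star$) applied to $\phi_2Z_a$ with $d=\ell=2$ gives $\dot Z_a(\phi_2\otimes\phi_2)=0$. Differentiating excludes this case.

\smallskip
\emph{Step 4: one change of gauge removes all the $A_a$.}

Put $E_{il}=A_i^t+(-1)^jA_l$. Under the variations of Step 3, $\log\mathsf c(\phi^i,\phi^l;z)$ changes by
\begin{equation}\label{variation}
\sum_{e,e'\ge0}(-1)^{e'}(e+e'+j-1)!\,(\phi^i_e,E_{il}\phi^l_{e'})\,z^{-e-e'-j}.
\end{equation}
If all states in Lemma \ref{relations} are $Z$'s or $Y$'s and $D=-j$, the resulting variation of \eqref{word} on their leading terms must vanish. Note also that $A_{-b}=A_b$, because the shift identifies $M(-b)$ with $M(b)$ and replaces $\phi$ by $-\phi$.

We begin with the blocks $t\to t$. Take a general chain $a_1,a_2,a_3$ in $\mathcal S$ with $k_2,k_3>0$, and put $c=a_1+a_2+a_3$. For $i<l\le3$, let $x_{il}$ be the state $[[e^{a_1},e^{a_2}],e^{a_3}]$ with the extra factor $(z_l-z_i)^{-j-2}$ inside the residue. It has level $\ell=k_2+k_3+j$. Up to a non-zero factor, its value on $(H_c,\phi_1)^\ell$ is
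\[
\Res_z z^{-k_2}(1-z)^{-\sigma}(z_l-z_i)^{-j-2}(1+\kappa z)^\ell,\qquad \kappa=\frac{\det(a_2,c)}{\det(a_3,c)} .
\]
As $a_3\to\infty$, the number $\kappa$ stays bounded and $|\sigma|\to\infty$. The top power of $\sigma$ dominates, so $x_{il}\ne0$.

Prolong the chain so as to detect $x_{il}$ with insertions from $N$ only (Lemma \ref{detect}), and insert $\gamma,\gamma'\in t$ in the places $i,l$. Only the term $(\gamma,E_{il}\gamma')$ of \eqref{variation} contributes, so it vanishes. The three equations give $A_1=A_2=A_3$ and $A_1^t=(-1)^{j+1}A_1$ on this block. The same result for the edge $a_1+a_2,\,a_3$ shows that $A_{a_1+a_2}$ has this block too.

For $j=1$ we also consider $\zeta_a=A_a^t|_N:N\to t$. Take a general chain with pairings $k,-k$, and insert one $\gamma\in t$ in the place $i$. By \eqref{variation},
\[
\sum_{l\ne i}C_{il}\bigl(\zeta_i(a_l)-w_l\bigr)=0 .
\]
Put $\mu=\zeta_1(a_2)-w_2$ and $\mu'=\zeta_2(a_1)-w_1$. By \eqref{binomials}, the cases $i=1,2$ read
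\begin{equation}\label{zeta}
w_3-\zeta_1(a_3)=\frac{(\sigma+k)(\sigma+k-1)}{k(k+1)}\mu,\qquad w_3-\zeta_2(a_3)=\frac{\sigma(\sigma+1)}{k(k+1)}\mu' .
\end{equation}
Their difference is a polynomial identity on the line of the $a_3$'s. Since $2\sigma+k=(a_2-a_1,a_3)$, it gives
\[
\mu=\mu',\qquad \zeta_1-\zeta_2=\frac{k-1}{k(k+1)}(a_1-a_2,\cdot\,)\,\mu .
\]
Evaluating at $a_1$, we get
\[
\zeta_1(a_1)-w_1=\frac{2k+(k-1)a_1^2}{k(k+1)}\,\mu .
\]
Thus $\mu$ depends only on $a_1$ and $k$, and $w_2$ is an affine function of $a_2$. Apply this to the edges $a_1+a_2,\,-a_3$. It shows that $w_3$ is an affine function of $a_3$, and then \eqref{zeta} forces $\mu=0$. Consequently $w_a=\zeta_a(a)$ and $\zeta_1=\zeta_2$. Also $\zeta_{a_1+a_2}(a_3)=w_3=\zeta_1(a_3)$ for infinitely many $a_3$, so $\zeta_{a_1+a_2}=\zeta_1$.

It follows that the $a\in\mathcal S$ for which $\zeta_a$ and the block $t\to t$ of $A_a$ are the same as for $v$ form a saturated set. Replace $\mathcal S$ by it. Let $W$ be the endomorphism with these two blocks and with $W^t=(-1)^{j+1}W$. The corresponding change of gauge does not affect lower weights, and it replaces $A_a$ by $A_a-W$. For $j=2$ all the $A_a$ now vanish.

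For $j=1$ we now have $\dot F_a=0$, and only $A_a(H)$ is left, where $H=H_a$. The weight one part of \eqref{ward}, with $\gamma_0=H$, $\gamma_i=\tau$ and $k_i=1$, says that
\[
\dot Z_a\bigl((H,\phi_2)\bigr)=\dot Z_a\bigl((H,\phi_1)(\tau,\phi_2)\bigr).
\]
The left side has degree $-1$, and its gradient vanishes because $\zeta_a=0$. So it is zero. The right side is $2p_a(\tau,A_aH)/q$. Hence $A_a=0$.

In the new gauge there is thus no non-zero term with $\rho=j$. By Step 2, $\dot Z_a=0$ for all $a\in\mathcal S$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First let $X=M(v)$. By \eqref{diagonal} and \eqref{ext}, $\Delta_X$ is a descendent of total degree $2n$ on $X\times X$. Let $\pi_{2i}$ be its part of bidegree $(2n-i,i)$, and put $\pi_{2i+1}=0$.

The composite $\pi_{2i}\circ\pi_{2l}$ is computed by integrating descendents of degree $2n-i+l$. By Proposition \ref{homogeneous} it vanishes for $i\ne l$, so the $\pi_{2i}$ are orthogonal projectors. They lift the K\"unneth projectors, because the cohomology of $\tH$ lies in degree zero. Likewise $\pi_{2k}\circ\delta_X\circ(\pi_{2i}\otimes\pi_{2l})$ involves integrals of degree $2n-k+i+l$, so it vanishes for $k\ne i+l$. As $c_i(X)$ is a descendent of degree $i$, it is fixed by $\pi_{2i}$.

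The projector $\pi_{4n}$ has the form $X\times c_X$ for a zero-cycle $c_X$ of degree one. Every other projector has positive degree in the first factor. So the action of $(\Delta_X-\pi_{4n})^{\otimes(2n+1)}$ on the small diagonal involves only integrals of degree above $2n$, and it is zero.

Every member of $\mathcal V$ is a specialization of $M(v)$, and $\mathcal V$ was arbitrary. Specialization preserves products, composition of correspondences, Chern classes and cohomology classes \cite[Section 20.3]{Ful}. This gives parts 1 and 3 for all $X$.

Finally, $\CH^1(X)$ injects into cohomology, so all divisors lie in $\CH^1(X)_{(0)}$. By multiplicativity, every polynomial of degree $2n$ in divisors and Chern classes lies in $\CH^{2n}(X)_{(0)}=\mathbb Qc_X$.
\end{proof}

\begin{remark}
The ring generated by divisors and Chern classes lies in $\CH^*(X)_{(0)}$ in every codimension. We do not prove that this graded piece injects into cohomology in the intermediate codimensions. That is one of Murre's general conjectures, and together with Theorem \ref{main} it would give the full Beauville--Voisin conjecture for $X$.
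\end{remark}

\begin{remark}
The argument has to be run on the generic member of $\mathcal V$, because Proposition \ref{triangle} uses $\Hom(\one,t)=0$. Varieties of higher Picard rank, including Hilbert schemes, are reached only by specialization.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AT} N.~Addington, R.~Thomas, Hodge theory and derived categories of cubic fourfolds, \emph{Duke Math. J.} 163 (2014).
\bibitem{Ap} A.~Apostolov, Moduli spaces of polarized irreducible symplectic manifolds are not necessarily connected, \emph{Ann. Inst. Fourier} 64 (2014); arXiv:1109.0175.
\bibitem{BM} A.~Bayer, E.~Macr\`i, Projectivity and birational geometry of Bridgeland moduli spaces, \emph{J. Amer. Math. Soc.} 27 (2014).
\bibitem{Baz} I.~Bazhov, On the Chow group of zero-cycles of Calabi--Yau hypersurfaces, arXiv preprint (2015).
\bibitem{B07} A.~Beauville, On the splitting of the Bloch--Beilinson filtration, in \emph{Algebraic cycles and motives}, vol.~2, Cambridge Univ. Press, 2007.
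\bibitem{BV} A.~Beauville, C.~Voisin, On the Chow ring of a K3 surface, \emph{J. Algebraic Geom.} 13 (2004).
\bibitem{Br} T.~Bridgeland, Stability conditions on K3 surfaces, \emph{Duke Math. J.} 141 (2008).
\bibitem{DDF} E.~Del Giudice, P.~Di Vecchia, S.~Fubini, General properties of the dual resonance model, \emph{Ann. Physics} 70 (1972).
\bibitem{FLV} L.~Fu, R.~Laterveer, C.~Vial, The generalized Franchetta conjecture for some hyper-K\"ahler varieties, \emph{J. Math. Pures Appl.} 130 (2019).
\bibitem{FTV} L.~Fu, Z.~Tian, C.~Vial, Motivic hyper-K\"ahler resolution conjecture, I: generalized Kummer varieties, \emph{Geom. Topol.} 23 (2019).
\bibitem{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{HM} J.~Harvey, G.~Moore, On the algebras of BPS states, \emph{Comm. Math. Phys.} 197 (1998).
\bibitem{Hu} D.~Huybrechts, The K3 category of a cubic fourfold, \emph{Compos. Math.} 153 (2017).
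\bibitem{HMS} D.~Huybrechts, E.~Macr\`i, P.~Stellari, Stability conditions for generic K3 categories, \emph{Compos. Math.} 144 (2008).
\bibitem{J} D.~Joyce, Enumerative invariants and wall-crossing formulae in abelian categories, arXiv:2111.04694.
\bibitem{Lo} W.~Lowen, Hochschild cohomology, the characteristic morphism and derived deformations, \emph{Compos. Math.} 144 (2008).
\bibitem{LV} W.~Lowen, M.~Van den Bergh, Hochschild cohomology of abelian categories and ringed spaces, \emph{Adv. Math.} 198 (2005).
\bibitem{MZ} A.~Marian, X.~Zhao, On the group of zero-cycles of holomorphic symplectic varieties, \emph{\'Epijournal G\'eom. Alg\'ebrique} 4 (2020).
\bibitem{Ma} E.~Markman, Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces, \emph{J. Reine Angew. Math.} 544 (2002).
\bibitem{MM} E.~Markman, S.~Mehrotra, Integral transforms and deformations of K3 surfaces, arXiv:1507.03108.
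\bibitem{MN} D.~Maulik, A.~Negu\c{t}, Lehn's formula in Chow and conjectures of Beauville and Voisin, \emph{J. Inst. Math. Jussieu} 21 (2022).
\bibitem{Mum} D.~Mumford, Rational equivalence of $0$-cycles on surfaces, \emph{J. Math. Kyoto Univ.} 9 (1969).
\bibitem{Mur} J.~Murre, On the motive of an algebraic surface, \emph{J. Reine Angew. Math.} 409 (1990).
\bibitem{OG} K.~O'Grady, Computations with modified diagonals, arXiv:1311.0757.
\bibitem{Ri} U.~Rie\ss, On Beauville's conjectural weak splitting property, \emph{Int. Math. Res. Not.} (2016).
\bibitem{SV} M.~Shen, C.~Vial, The Fourier transform for certain hyperK\"ahler fourfolds, \emph{Mem. Amer. Math. Soc.} 240 (2016).
\bibitem{Si} B.~Siebert, Virtual fundamental classes, global normal cones and Fulton's canonical classes, in \emph{Frobenius manifolds}, Vieweg, 2004.
\bibitem{TV} B.~To\"en, M.~Vaqui\'e, Moduli of objects in dg-categories, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 40 (2007).
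\bibitem{Vi} C.~Vial, On the motive of some hyperK\"ahler varieties, \emph{J. Reine Angew. Math.} 725 (2017).
\bibitem{V08} C.~Voisin, On the Chow ring of certain algebraic hyper-K\"ahler manifolds, \emph{Pure Appl. Math. Q.} 4 (2008).
\bibitem{V15} C.~Voisin, Some new results on modified diagonals, \emph{Geom. Topol.} 19 (2015).
\end{thebibliography}

\end{document}
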